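\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\cO}{\mathcal{O}}

\title[Robust cycles from cycles of arbitrary co-index]{Robust heterodimensional cycles from cycles of arbitrary co-index between horseshoes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study diffeomorphisms with a heterodimensional cycle of arbitrary co-index joining two non-trivial basic sets. For every $1\le r\le\infty$, we prove that such a diffeomorphism is a $C^r$ limit of diffeomorphisms with cycles of co-index one, and therefore of diffeomorphisms with $C^1$ robust cycles. Nothing is assumed about the multipliers, about domination, or about the way the invariant manifolds meet.

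The main tool is a $C^\infty$ connecting lemma for horseshoes. Its proof is a counting argument: a long heteroclinic orbit has too few points to visit all the places where a perturbation can be made.

We also give criteria that apply to cycles between saddles. As a consequence of the main result, robust cycles, cycles of co-index one, and cycles between non-trivial basic sets have the same closure in every $C^r$ topology.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Framework}
In the program of Palis \cite{Pal00}, two bifurcations are expected to account for all non-hyperbolic dynamics: homoclinic tangencies and heterodimensional cycles. This paper is about the second one.

Let $M$ be a closed manifold. A \emph{basic set} of a diffeomorphism of $M$ is a compact, transitive, locally maximal hyperbolic set. It is \emph{non-trivial} if it is not a periodic orbit, and its \emph{u-index} is the dimension of its unstable bundle. Two basic sets $\Lambda$ and $\Gamma$ of u-indices $\ell$ and $\ell+k$, with $k\ge1$, form a \emph{(heterodimensional) cycle of co-index $k$} if
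\[
W^u(\Gamma)\cap W^s(\Lambda)\neq\emptyset\qquad\text{and}\qquad W^u(\Lambda)\cap W^s(\Gamma)\ne\emptyset .
\]
We also say that the cycle has \emph{type} $(\ell,\ell+k)$. The second intersection lacks $k$ dimensions to be transverse, and we call it \emph{fragile}. The cycle is \emph{$C^r$ robust} if the continuations $\Lambda_g$ and $\Gamma_g$ form a cycle for every $g$ in a $C^r$ neighbourhood of the diffeomorphism.

Robust cycles produce open sets of non-hyperbolic diffeomorphisms, as in the examples of Abraham and Smale \cite{AS70}. A basic problem is to decide whether every cycle is a limit of robust ones. This would be the counterpart of Newhouse's theorem on tangencies. For co-index one the problem was solved by Bonatti and D\'iaz \cite{BD08} in the $C^1$ topology, and by Li and Turaev in higher regularity.

\begin{thm}[{\cite[Theorem A]{LT24}}]\label{t.LT}
Let $1\le r\le\infty$. Every $C^r$ diffeomorphism with a cycle of co-index one between two saddles is a $C^r$ limit of diffeomorphisms with a $C^1$ robust cycle.
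\end{thm}

We remove the restriction on the co-index for cycles between non-trivial sets.

\begin{mainthm}\label{t.main}
Let $1\le r\le\infty$ and let $f\in\Diff^r(M)$ have a cycle, of any co-index, between two non-trivial basic sets. Then every $C^r$ neighbourhood of $f$ contains a diffeomorphism with a cycle of co-index one between saddles, and a diffeomorphism with a $C^1$ robust cycle.
\end{mainthm}

In particular, the theorem applies to every cycle between two saddles whose homoclinic classes are non-trivial. It also identifies the closure of the set of robust cycles.

\begin{cor}\label{c.closure}
Let $1\le r\le\infty$. The following subsets of $\Diff^r(M)$ have the same closure: the diffeomorphisms having
\begin{enumerate}
\item a cycle between two non-trivial basic sets,
\item a cycle of co-index one,
\item a $C^r$ robust cycle of some co-index,
\item a $C^1$ robust cycle.
\end{enumerate}
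Moreover, if the continuations of two basic sets, trivial or not, form a cycle for a dense subset of an open set $\mathcal U\subset\Diff^r(M)$, then $C^1$ robust cycles are dense in $\mathcal U$.
\end{cor}

\begin{remark}[Scope]
Theorem~\ref{t.main} does not settle the problem for all cycles. If one of the sets is a saddle with trivial homoclinic class, we reach the conclusion only under the hypotheses of Corollary~\ref{c.closure} or of Theorem~\ref{t.local} below. Also, we do not claim that the new cycles involve the initial sets, or that they have the initial co-index.
\end{remark}

\begin{Question}
Does Theorem~\ref{t.main} remain true, for large $r$, when one of the two sets is a saddle with trivial homoclinic class?
\end{Question}

\subsection{Crossing a dimension gap larger than one}
The robust cycles in \cite{BD08,LT24} are supported by blenders \cite{BD96}, which are found in a small neighbourhood of the initial cycle. Blenders also give examples of robust cycles of higher co-index \cite{BKR14,Asa22}, but these examples do not come from the unfolding of a given cycle.

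The closest work to ours is that of Barrientos, D\'iaz, Ki, Lizana and P\'erez \cite{BDKLP}. They consider \emph{non-escaping} cycles. These are partially hyperbolic cycles of co-index two in which the strong stable manifold of one saddle and the strong unstable manifold of the other take part in the heteroclinic intersection. By $C^1$ perturbation they obtain robust cycles of co-indices one and two at the same time. They also point out the difficulty that their hypothesis avoids: when the co-index exceeds one, orbits may escape along the central directions instead of returning. Earlier, Kiriki and Soma \cite{KS12} obtained robust cycles near some cycles whose transverse intersection contains a sphere, under additional open conditions.

We keep the idea of \cite{BDKLP} that strong manifolds are what makes orbits return, but we do not assume that they meet the cycle. We follow the transverse heteroclinic intersection as far as it goes and prove a dichotomy. Either it closes up, and then it folds, or it runs off to infinity, and then a perturbation makes it meet a strong manifold.

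The second alternative requires a connecting lemma. For $r\ge2$ we cannot use Hayashi's lemma \cite{Hay97}, and the orbits to be connected may be recurrent in a way that we do not control. Our solution is to leave these orbits untouched and to move the horseshoe instead.

Some ingredients are borrowed. The reduction to one-dimensional central maps follows \cite{BD08,BDK12,LT24}. We justify it with the implicit function theorem on sequences, as in the anti-integrable limit of \cite{AA90}. Displacing a point of a hyperbolic set across strong stable leaves by acting on its past is an idea present in \cite{CP15}. Smooth perturbations placed along a coded orbit, in balls much larger than the displacement, are used in \cite{CV01}. To our knowledge, the counting argument that finds an unvisited ball is new.

\section{Setting, toy computation, and outline of the proof}

In Section~\ref{ss.setting} we state the two results that lead to Theorem~\ref{t.main}. Section~\ref{ss.toy} explains informally why both are needed, and Section~\ref{ss.org} describes the rest of the paper.

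From now on $\Lambda$ and $\Gamma$ are basic sets of u-indices $\ell$ and $\ell+k$, with $k\ge2$, and $s=\dim M-\ell-k$. The orbit of a point $P$ is denoted by $\cO(P)$. The symbol $W^s(P)$ stands for the stable manifold of the point, not of its orbit.

\subsection{Strong connections and compact intersections}\label{ss.setting}
Suppose that the stable bundle of a basic set has a dominated splitting $E^s=E^{ss}\oplus E^c$ with $\dim E^c=1$. Each stable manifold is then foliated by \emph{strong stable leaves} $W^{ss}(\cdot)$, which have codimension one in it \cite{HPS77}. Symmetrically, $W^{uu}(\cdot)$ denotes strong unstable leaves of codimension one in the unstable manifolds.

For $x\in\Lambda$ and $x'\in\Gamma$, we write $Z(x',x)$ for the set $W^u(x')\cap W^s(x)$, viewed as a closed subset of the product $W^u(x')\times W^s(x)$. Here each factor carries its own manifold topology.

\begin{defi}[Strong connection, compact intersection]
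We consider two properties of a pair $(x',x)\in\Gamma\times\Lambda$.
\begin{enumerate}
\item[(SC)] $W^u(x')\cap W^{ss}(x)\ne\emptyset$ or $W^{uu}(x')\cap W^s(x)\neq\emptyset$.
\item[(CI)] $Z(x',x)$ has a compact connected component containing a point of transverse intersection.
\end{enumerate}
\end{defi}

\begin{defi}[Split cycle]
A cycle between saddles $P$ and $Q$ of u-indices $\ell$ and $\ell+k$ is \emph{split} if each of the $k$ weakest contracting multipliers of $P$, and each of the $k$ weakest expanding multipliers of $Q$, is simple and is the only multiplier of that saddle with its modulus.
\end{defi}

The first result makes no assumption on the homoclinic classes of the saddles.

\begin{mainthm}\label{t.local}
Let $1\le r\le\infty$ and let $f\in\Diff^r(M)$ have a split cycle between saddles $P$ and $Q$. If $(Q,P)$ satisfies \emph{(SC)} or \emph{(CI)}, then $f$ is a $C^r$ limit of $C^\infty$ diffeomorphisms with a cycle of co-index one between saddles.
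\end{mainthm}

\begin{defi}[Simple horseshoe]
A basic set is a \emph{simple horseshoe with saddle $P$} if
\begin{enumerate}
\item[(H1)] it has a dominated splitting into line bundles, and
\item[(H2)] it contains the saddle $P$ and a homoclinic point $H$ of $\cO(P)$ whose orbit meets neither $W^{ss}(P)$ nor $W^{uu}(P)$.
\end{enumerate}
\end{defi}

The second result is the connecting lemma.

\begin{mainthm}\label{t.connecting}
Let $\Lambda$ and $\Gamma$ be simple horseshoes of $f\in\Diff^\infty(M)$, with saddles $P$ and $Q$. Suppose that $W^u(Q)$ and $W^s(P)$ have a transverse intersection, and let $Y\in W^u(\cO(P))\cap W^s(\cO(Q))$. Then there is $g$, arbitrarily $C^\infty$ close to $f$ and equal to $f$ on the orbits of $P$, $Q$, and $Y$, such that some pair $(x',x)\in\Gamma_g\times\Lambda_g$ satisfies \emph{(SC)} or \emph{(CI)}.
\end{mainthm}

\subsection{Toy computation}\label{ss.toy}
This subsection is heuristic and is not used in the proofs. Take $k=2$, with central multipliers $\alpha_1<\alpha_2<1$ at $P$ and $1<\beta_1<\beta_2$ at $Q$. A point of $W^u(Q)\cap W^s(P)$ has central coordinates $(\xi,u)$ as seen from $Q$, and a weakest stable coordinate $T$ as seen from $P$. Consider an orbit that follows this point and then spends $m$ iterates near $P$ and $n$ iterates near $Q$, with $\alpha_2^m\beta_2^n$ of order one. It closes up when the fragile connection is displaced by about
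\[
(\beta_1^{-n}\xi,\ \beta_2^{-n}u-\alpha_2^mT).
\]
If $\xi$ and $T$ vary in short intervals away from zero, the first entry determines $n$ and the second then determines $m$. No room is left for two interacting orbits. Room appears if $\xi$ or $T$ vanishes, which is (SC), or if the intersection folds, which is a consequence of (CI).

The remaining case is an intersection that goes to infinity while $\xi$ and $T$ stay bounded. It contains orbits that need a long time $N$ to travel from $\Gamma$ to $\Lambda$. Boundedness forces these orbits to be exponentially close to a strong connection. We shall find about $N+\sqrt N$ disjoint balls, in each of which the connection could be completed. The $N$ uncontrolled points of the orbit cannot visit all of them.

\subsection{Organization}\label{ss.org}
Section~\ref{s.pert} collects the local perturbations that we use. In Section~\ref{s.quotient} we derive the one-dimensional quotient dynamics of a split cycle and translate some of its configurations into cycles of co-index one. Theorem~\ref{t.local} is proved in Section~\ref{s.local}. Section~\ref{s.sparse} constructs the reference orbits that carry the balls, and Section~\ref{s.count} proves Theorem~\ref{t.connecting}. The proof of Theorem~\ref{t.main} is completed in Section~\ref{s.main}. Section~\ref{s.conseq} contains consequences and examples.

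\begin{convention}
Unless another topology is named, perturbations are arbitrarily small in the $C^\infty$ topology. We keep the names of the objects after a perturbation.
\end{convention}

\section{Local perturbations and simple horseshoes}\label{s.pert}

We first explain how connections are recovered after a perturbation. Then we show that simple horseshoes are dense.

\subsection{Restoring connections}

\begin{lem}[Restoring a connection]\label{l.restore}
Let $\Lambda_1,\Lambda_2$ be disjoint basic sets of $f$, let $x_i\in\Lambda_i$, and let $V$ be a small neighbourhood of a point $z\in W^u(x_1)\cap W^s(x_2)$. Suppose that $f_n\to f$ in the $C^1$ topology and that $x_{i,n}\to x_i$, where $x_{i,n}$ lies in the continuation of $\Lambda_i$ for $f_n$.

Then for large $n$ there are diffeomorphisms $\varphi_n$, supported in $V$ and tending to the identity in the $C^\infty$ topology, such that $W^u(x_{1,n})$ meets $W^s(x_{2,n})$ for $f_n\circ\varphi_n$. The same holds with $W^{ss}$ in place of $W^s$, or $W^{uu}$ in place of $W^u$, when these are defined.
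\end{lem}

\begin{proof}
Local invariant manifolds, strong or not, depend continuously on the map and on the base point. Hence there are points $z_n^-\in W^u(x_{1,n},f_n)$ and $z_n^+\in W^s(x_{2,n},f_n)$ converging to $z$, such that the negative iterates of $z_n^-$ and the positive iterates of $z_n^+$ stay outside $V$. Choose $\varphi_n$ with $\varphi_n(z_n^-)=z_n^+$.
\end{proof}

\begin{remark}\label{r.restore}
Connections lying on different orbits can be restored simultaneously, using disjoint small neighbourhoods. In a basic set, the stable and the unstable manifold of any periodic orbit meet the set in dense subsets. We can therefore choose the points $x_{i,n}$ so that the new connection joins any prescribed periodic orbits of the two continuations. When the dimensions allow it, a further perturbation makes the connection transverse.
\end{remark}

\begin{lem}[Openness of compact intersections]\label{l.open}
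Suppose that $(x',x)\in\Gamma\times\Lambda$ satisfies \emph{(CI)}, and let $Y\in W^u(\Lambda)\cap W^s(\Gamma)$. Then $Y$ has a neighbourhood $V$ with the following property. If $g$ is $C^1$ close to $f$ and a pair in $\Gamma_g\times\Lambda_g$ is close to $(x',x)$, then this pair satisfies \emph{(CI)} with a component whose orbits avoid $V$.
\end{lem}

\begin{proof}
Write $Z=Z(x',x)$ and let $Z_0$ be the compact component. Since $Z$ is locally compact, $Z_0$ has a compact open neighbourhood in $Z$. So there is a relatively compact open set $O\subset W^u(x')\times W^s(x)$ that contains $Z_0$ and whose boundary misses $Z$.

Compact parts of the invariant manifolds vary continuously in the $C^1$ topology, so $O$ can be transported to the nearby manifolds. Its boundary still contains no intersection point, and the transverse point has a continuation in $O$. The component of this continuation lies in $O$ and is thus compact.

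Finally, the union of $\Lambda$, $\Gamma$, and the $f$-orbits of the points of $Z\cap O$ is a compact set that does not contain $Y$. The $g$-orbits of the intersection points in $O$ stay close to this set.
\end{proof}

\subsection{Simple horseshoes}
We use the following theorem of Bezerra and Moreira \cite{BM21}: an arbitrarily $C^r$ small perturbation of a diffeomorphism with a horseshoe produces, in the continuation of the horseshoe, a periodic point whose multipliers are real and simple.

\begin{lem}\label{l.simple}
Let $\Lambda_0$ be a non-trivial basic set of $f\in\Diff^r(M)$. There are $C^\infty$ diffeomorphisms, arbitrarily $C^r$ close to $f$, for which the continuation of $\Lambda_0$ contains a simple horseshoe. Being a simple horseshoe is a $C^1$ open property.
\end{lem}

\begin{proof}
The set $\Lambda_0$ contains a horseshoe. By the theorem just quoted and a further approximation, we may assume that $f$ is $C^\infty$ and that the multipliers of some saddle $P\in\Lambda_0$ are real with distinct moduli.

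Let $H\in\Lambda_0$ be a homoclinic point of $\cO(P)$. A perturbation near $H$ takes its orbit off $W^{ss}(P)$ and $W^{uu}(P)$. Another one puts in general position, at $H$, the flag of fast subspaces transported from the past and the flag of slow subspaces transported from the future. Then $\cO(P)\cup\cO(H)$ has a dominated splitting into lines, and so does every invariant set in a small neighbourhood of it.

By the Birkhoff--Smale theorem, this neighbourhood contains a basic set containing $P$ and $H$. It lies in $\Lambda_0$ by local maximality. Conditions (H1) and (H2) are open.
\end{proof}

\section{Split cycles and their quotient dynamics}\label{s.quotient}

In this section $f\in\Diff^\infty(M)$ has a split cycle between saddles $P$ and $Q$. In Section~\ref{ss.returns} we compute the limit of the return maps of an unfolding. In Section~\ref{ss.dictionary} we show that a certain pair of periodic orbits of the limit gives a cycle of co-index one.

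\subsection{General position and return maps}\label{ss.returns}
Let $\pi_P$ and $\pi_Q$ be twice the periods of $P$ and $Q$. We say that the cycle is \emph{in general position} if conditions (G1)--(G3) below hold.

\smallskip\noindent
(G1) \emph{Local dynamics.} There are $C^\infty$ charts $(y,w)\in\R^{s+k}\times\R^\ell$ at $P$ and $(v,\xi,u,\zeta)\in\R^s\times\R^{k-1}\times\R\times\R^\ell$ at $Q$ in which
\[
f^{\pi_P}(y,w)=(A_yy,\,A_ww),\qquad f^{\pi_Q}(v,\xi,u,\zeta)=(B_vv,\,B_\xi\xi,\,\beta u,\,B_\zeta\zeta).
\]
The matrices $A_y$ and $B_v$ are contracting and $A_w$ is expanding. The eigenvalues of $B_\xi$ have moduli in $(1,\beta)$, and those of $B_\zeta$ have moduli greater than $\beta$. We denote by $\alpha\in(0,1)$ the largest eigenvalue of $A_y$, and by $T$ the component of $y$ along its eigendirection. Thus $W^{ss}_{\rm loc}(P)=\{w=0,\ T=0\}$.

\smallskip\noindent
(G2) \emph{Irrationality.} The ratio $\log\alpha/\log\beta$ is irrational.

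\smallskip\noindent
(G3) \emph{Fragile transition.} An iterate of $f$ sends a point $Y^-\in W^u_{\rm loc}(P)$ to a point $Y^+\in W^s_{\rm loc}(Q)$. For this iterate, the matrices $\partial\zeta/\partial w$ and $\partial(u,\zeta)/\partial(T,w)$ are invertible at $Y^-$.

\smallskip
By (G3), the transition can be written in cross form. Its remaining coordinates are smooth functions of the initial $y$ and the final $\zeta$:
\[
w=\mathsf W(y,\zeta),\qquad v=\mathsf V(y,\zeta),\qquad \xi=\Xi(y,\zeta),\qquad u=\mathsf U(y,\zeta).
\]
Here $\Xi(0,0)=0$, $\mathsf U(0,0)=0$, and $c:=\partial\mathsf U/\partial T(0,0)\ne0$.

We extend the two charts along $W^s(P)$ and $W^u(Q)$ by the dynamics, so that the linear formulas in (G1) remain valid. Fix a point $z_*\in W^u(Q)\cap W^s(P)$ and a small neighbourhood $N$ of it. Both coordinate systems are defined on $N$, and the local piece of the intersection is
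\[
\Sigma=\{z\in N: v(z)=0,\ w(z)=0\}.
\]

\begin{remark}[Perturbations near $z_*$]\label{r.freedom}
We take the charts at the saddles small enough, and $N$ disjoint from the orbit of $Y^\pm$. If $\varphi$ is supported in $N$, replacing $f$ by $f\circ\varphi$ preserves (G1)--(G3) and the coordinates $(v,\xi,u,\zeta)$ on $N$. It replaces $(y,w)$ by $(y,w)\circ\varphi$. So we can make any small compactly supported change to the map that relates the two coordinate systems.

Suppose that the intersection is transverse at $z_*$. Then the restrictions of $(\xi,u,\zeta)$ and of $y$ to $\Sigma$ are embeddings. Small compactly supported changes of these embeddings extend to diffeomorphisms of the two coordinate spaces that preserve $\{v=0\}$ and $\{w=0\}$. Hence any such changes are realized, independently, by a perturbation of $f$.
\end{remark}

Given $\xi_0\in\R^{k-1}$, $\tau\in\R$, and a large $n$, let $f_{n,\tau}$ be $f$ followed by a diffeomorphism supported in a fixed small ball around $Y^+$. We take this diffeomorphism equal, near $Y^+$, to the translation of $(\xi,u)$ by $(B_\xi^{-n}\xi_0,\ \beta^{-n}\tau)$. We can arrange that $f_{n,\tau}\to f$ as $n\to\infty$, uniformly for bounded $\tau$.

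Consider the iterate of $f_{n,\tau}$ made of $m$ turns of length $\pi_P$ towards $P$, the fragile transition, and $n$ turns of length $\pi_Q$ away from $Q$. For large $m$ and $n$, it takes $z\in N$ to $z'\in N$ along this itinerary exactly when
\begin{equation}\label{e.return}
\begin{aligned}
w(z)&=A_w^{-m}\mathsf W(\ast), &\qquad v(z')&=B_v^n\mathsf V(\ast),\\
\xi(z')&=\xi_0+B_\xi^n\,\Xi(\ast), &\qquad u(z')&=\tau+\beta^n\mathsf U(\ast),
\end{aligned}
\end{equation}
where $\ast=\big(A_y^my(z),\,B_\zeta^{-n}\zeta(z')\big)$.

Let $\sigma$ be any number with the sign of $c$. By (G2), there is a sequence of pairs $(m,n)\to(\infty,\infty)$ with $c\,\alpha^m\beta^n\to\sigma$.

\begin{lem}[Limit of the returns]\label{l.limit}
Along this sequence, equations \eqref{e.return} converge in the $C^1$ topology on $N\times N$ to
\begin{equation}\label{e.limit}
w(z)=0,\qquad v(z')=0,\qquad \xi(z')=\xi_0,\qquad u(z')=\tau+\sigma T(z).
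\end{equation}
If $m$ is replaced by $m+1$, the limit is the same with $\alpha\sigma$ in place of $\sigma$.
\end{lem}

\begin{proof}
We have $\beta^nB_\zeta^{-n}\to0$, while $\beta^nA_y^m$ tends to $\sigma/c$ times the projection on the $T$-axis. In particular, $\ast$ is $O(\beta^{-n})$ in the $C^1$ norm. Since $\mathsf U$ and $\Xi$ vanish at the origin, $\beta^n\mathsf U(\ast)$ tends to $\sigma T(z)$ and $\beta^n\Xi(\ast)$ stays bounded, both in the $C^1$ norm. Finally, $A_w^{-m}$, $B_v^n$, and $\beta^{-n}B_\xi^n$ tend to zero.
\end{proof}

\subsection{From loops to cycles}\label{ss.dictionary}
Points that have both a predecessor and a successor under \eqref{e.limit} lie on
\[
\gamma=\{z\in\Sigma:\xi(z)=\xi_0\}.
\]
A point of $\gamma$ is \emph{regular} if $(v,\xi,w,u)$ are local coordinates at it and $dT/du\ne0$ along $\gamma$ there.

\begin{defi}[Loops]
A \emph{loop} for the parameters $(\xi_0,\sigma,\tau)$ consists of regular points $z_0,\dots,z_{p-1},z_p=z_0$ and numbers $\sigma_i\in\{\sigma,\alpha\sigma\}$ such that
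\[
u(z_{i+1})=\tau+\sigma_iT(z_i),\qquad 0\le i<p.
\]
Its \emph{base} is $u(z_0)$. Its \emph{multiplier} is $\mu=\prod\mu_i$, where $\mu_i=\sigma_i\,\frac{dT}{du}(z_i)$. If $\mu\ne1$, the loop has a continuation for nearby $\tau$, and its \emph{speed} is the derivative of the base with respect to $\tau$.
\end{defi}

\begin{prop}\label{p.loops}
Suppose that for some $(\xi_0,\sigma,\tau_0)$ with $\sigma c>0$ there are two loops with the same base, different speeds, and multipliers $|\mu^-|<1<|\mu^+|$. Then $f$ is a $C^\infty$ limit of diffeomorphisms with a cycle of type $(\ell,\ell+1)$ between saddles.
\end{prop}

\begin{proof}
For $\epsilon,\epsilon'\in\{-,+\}$, let $\mathbf z^{\epsilon\epsilon'}=(z_i)_{i\in\Z}$ be the sequence that repeats the loop $\epsilon$ for $i<0$ and the loop $\epsilon'$ for $i\ge0$. The two loops have the same base. So each of these four sequences solves \eqref{e.limit} at every step, with coefficient $\sigma_i$ and $\tau=\tau_0$.

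We look for nearby sequences solving \eqref{e.return} at every step, with $m$ or $m+1$ according to $\sigma_i$. Such sequences lie on orbits of $f_{n,\tau}$. This is an equation in $\ell^\infty(\Z,\R^{\dim M})$. Only finitely many maps occur in it, so by Lemma~\ref{l.limit} it converges in the $C^1$ topology to the limit equation.

\smallskip\noindent\emph{The linearized problems.}
Use the coordinates $(e,w,u)$ at each $z_i$, where $e=(v,\xi-\xi_0)\in\R^{s+k-1}$. The linearization of the $i$th limit equation is
\begin{equation}\label{e.linear}
\big(\delta w_i,\ \delta e_{i+1},\ \delta u_{i+1}-\mu_i\,\delta u_i-\delta\tau+(\text{terms in }\delta e_i,\delta w_i)\big).
\end{equation}
The system is triangular, so we only need to solve $\delta u_{i+1}-\mu_i\delta u_i-\delta\tau=r_i$ in bounded sequences, for a given bounded $(r_i)$.
\begin{itemize}
\item For $\mathbf z^{--}$ and $\mathbf z^{++}$, with $\delta\tau=0$, there is a unique solution because $|\mu^\pm|\neq1$.
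\item For $\mathbf z^{+-}$, with $\delta\tau=0$, the recursion contracts forwards for $i\ge0$ and backwards for $i<0$. There is a unique solution for each prescribed $\delta u_0$.
\item For $\mathbf z^{-+}$, the equations with $i<0$ have a unique bounded solution, and so do those with $i\ge0$. Each gives a value of $\delta u_0$. These values are affine functions of $\delta\tau$ whose slopes are the two speeds. They agree for exactly one $\delta\tau$.
\end{itemize}
Thus all four problems have invertible linearization, provided that we fix $u_0$ in the case $+-$ and treat $\tau$ as an unknown in the case $-+$.

\smallskip\noindent\emph{The orbits.}
By the implicit function theorem, for large $n$ the problem $-+$ has a solution with parameter $\tau_n\to\tau_0$. For $\tau=\tau_n$ the other three problems also have solutions. The four solutions converge uniformly to the sequences $\mathbf z^{\epsilon\epsilon'}$.

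The solutions of the problems $--$ and $++$ are unique in neighbourhoods whose size does not depend on $n$. Hence they are periodic, and they give periodic points $R^-$ and $R^+$ of $f_{n,\tau_n}$. Shift the solution of the problem $+-$ or $-+$ by multiples of the length of the relevant loop. Any limit of these shifts solves a periodic problem inside the neighbourhood of uniqueness. Therefore these two solutions are heteroclinic orbits, from $\cO(R^+)$ to $\cO(R^-)$ and from $\cO(R^-)$ to $\cO(R^+)$.

\smallskip\noindent\emph{The indices.}
Linearize \eqref{e.return} along $R^\pm$, with $\tau$ fixed, and impose $\delta z_p=\lambda\,\delta z_0$. The determinant of the resulting system is a non-zero multiple of the characteristic polynomial of the return map at $R^\pm$. By \eqref{e.linear}, it converges coefficientwise to $\pm\lambda^{s+k-1}(\lambda-\mu^\pm)$. So $s+k-1$ multipliers tend to zero, one tends to $\mu^\pm$, and the other $\ell$ tend to infinity. For large $n$, the points $R^-$ and $R^+$ are saddles of u-indices $\ell$ and $\ell+1$.
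\end{proof}

\section{Proof of Theorem~\ref{t.local}}\label{s.local}

We first put the cycle in general position. Then we exhibit the loops required by Proposition~\ref{p.loops} under each of the two hypotheses.

\subsection{Reduction to general position}
Replacing $f$ by $f^{-1}$ exchanges the two cases of (SC). So we assume that $W^u(Q)\cap W^{ss}(P)\ne\emptyset$ or that (CI) holds.

Approximate $f$ in the $C^r$ topology by $C^\infty$ Kupka--Smale diffeomorphisms for which the multipliers of each of the two saddles are non-resonant and (G2) holds. These are residual conditions. Sternberg's theorem \cite{Ste58} then gives (G1). Lemma~\ref{l.restore} restores the fragile connection and, in the first case, the strong connection.

In the case (CI), we use Lemma~\ref{l.open} and restore the fragile connection inside the neighbourhood $V$ given there. Then $Z(Q,P)$ has a component $\Sigma_0$ made of transverse intersections, which is a compact $k$-dimensional manifold without boundary.

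A last perturbation of the derivative at a point of the fragile orbit gives (G3).

\subsection{Strong connections}
Take $z_*\in W^u(Q)\cap W^{ss}(P)$, so that $T(z_*)=0$. Put $\xi_0=\xi(z_*)$ and $\tau_0=u(z_*)$. By Remark~\ref{r.freedom}, perturbing the derivative at $z_*$ makes this point regular. Choose $\sigma$ with the sign of $c$ such that $\mu=\sigma\,\frac{dT}{du}(z_*)$ satisfies $1<|\mu|<1/\alpha$.

The point $z_*$ is a loop of length one for each of the coefficients $\sigma$ and $\alpha\sigma$. These loops have the same base, multipliers $\mu$ and $\alpha\mu$, and distinct speeds $1/(1-\mu)$ and $1/(1-\alpha\mu)$. Proposition~\ref{p.loops} applies.

\subsection{Compact intersections}
We need an elementary fact about convex curves.

\begin{lem}\label{l.convex}
Let $C$ be a smooth simple closed curve of positive curvature in the $(u,T)$-plane, and fix a sign. There are a number $\sigma$ of that sign, a number $\tau$, and distinct points $p,p',p''\in C$ such that
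\[
u(p)=u(p')=\tau+\sigma T(p)=\tau+\sigma T(p''),\qquad u(p'')=\tau+\sigma T(p'),
\]
and $\sigma\,\frac{dT}{du}(p)=-1$.
\end{lem}

\begin{proof}
For the positive sign, let $p$ run over the open arc that goes from the highest point of $C$ to its rightmost point. Let $p'$ be the other point of $C$ on the vertical line through $p$, and $p''$ the other point on the horizontal line. Put
\[
\sigma=\frac{u(p'')-u(p)}{T(p')-T(p)}>0,\qquad \tau=u(p)-\sigma T(p).
\]
The identities involving $\tau$ then hold. As $p$ tends to the highest point, both $\sigma$ and the slope $dT/du$ tend to zero. As $p$ tends to the rightmost point, they tend to $+\infty$ and $-\infty$, respectively. So their product equals $-1$ for some $p$. For the negative sign, use the leftmost point instead.
\end{proof}

Write $\xi=(\xi_1,\hat\xi)\in\R\times\R^{k-2}$, and let $z_*$ be a maximum point of $\xi_1$ on $\Sigma_0$. By Remark~\ref{r.freedom}, we can assume that this maximum is non-degenerate and that $(\hat\xi,u,T)$ are local coordinates on $\Sigma$ at $z_*$.

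On the surface $\{\hat\xi=\hat\xi(z_*)\}\subset\Sigma$, the function $\xi_1$ has a non-degenerate maximum in the coordinates $(u,T)$. Take $\xi_0=(\xi_1(z_*)-\varepsilon,\ \hat\xi(z_*))$ with $\varepsilon>0$ small. Then $\xi_0$ is a regular value of $\xi|_\Sigma$ near $z_*$, and $(u,T)$ embeds $\gamma$ as a closed curve of positive curvature. Apply Lemma~\ref{l.convex} to this curve, with the sign of $c$.

Let $m_0,m_1,m_2$ be the values of $\sigma\,dT/du$ at $p,p',p''$. We now perturb the functions $u$ and $T$ near these three points, keeping their values there and leaving $\xi$ unchanged. This moves the three tangent directions independently. First we make $m_1$ and $m_2$ finite and non-zero, with $|m_1m_2|\ne1$. Then we move $m_0$ slightly from $-1$ so that $|m_0|$ and $|m_1m_2|$ lie on opposite sides of $1$ and
\[
\frac1{1-m_0}\ne\frac{1+m_2}{1-m_1m_2}.
\]
Now $(p)$ and $(p',p'')$ are loops with the same base and with multipliers $m_0$ and $m_1m_2$. Their speeds are the two sides of this inequality. Proposition~\ref{p.loops} applies, and Theorem~\ref{t.local} is proved.\qed

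\section{Strong stable leaves and sparse orbits}\label{s.sparse}

In this section $\Lambda$ is a simple horseshoe of $f\in\Diff^\infty(M)$, with saddle $P$ and homoclinic point $H$. We write $E^s=E^{ss}\oplus E^c$ with $\dim E^c=1$. For small $\delta>0$, let
\[
W^s_\delta(x)=\{q: d(f^nq,f^nx)\le\delta\text{ for all }n\ge0\}.
\]
We first define a coordinate that labels the strong stable leaves. Then we construct an orbit that never repeats itself at subexponential scales.

\subsection{The weak stable coordinate}
Put $\lambda_n(x)=\|Df^n|_{E^c(x)}\|$. These numbers decay exponentially, uniformly in $x\in\Lambda$.

\begin{lem}[Weak stable coordinate]\label{l.T}
For each $x\in\Lambda$ there is a $C^1$ submersion $T_x\colon W^s(x)\to\R$, defined up to sign, with the following properties.
\begin{enumerate}
\item $T_x(x)=0$ and $T_{f^nx}\circ f^n=\pm\lambda_n(x)\,T_x$.
\item The restriction of $T_x$ to $W^s_\delta(x)$ depends continuously on $x$, up to sign.
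\item For $q,q'\in W^s(x)$, the following are equivalent: $T_x(q)=T_x(q')$; the points lie on the same strong stable leaf; and
\begin{equation}\label{e.leaf}
d(f^nq,f^nq')=o\big(\|Df^n|_{T_qW^s(x)}\|\big)\qquad\text{as }n\to\infty.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Domination gives $\|Df^n|_{E^s(x)}\|\le C\lambda_n(x)$. For $q\in W^s_\delta(x)$, the usual bounded distortion estimate then gives
\[
\|Df^n|_{T_qW^s(x)}\|\le C\lambda_n(x),\qquad d(f^nq,f^nx)\le C\lambda_n(x)\,d(q,x).
\]
Let $\eta$ be a covector at $x$ that vanishes on $E^{ss}\oplus E^u$ and has norm one on $E^c$. Its transport $\eta_n=\eta\circ Df^{-n}$ has norm at most $C/\lambda_n(x)$. Put $v_n(q)=\exp_{f^nx}^{-1}(f^nq)$ and
\[
T_x(q)=\lim_{n\to\infty}\eta_n(v_n(q)).
\]
Since $v_{n+1}=Df(f^nx)\,v_n+O(|v_n|^2)$, the difference of consecutive terms is $O(\lambda_n(x)\,d(q,x))$. The same bound holds for its derivative along $W^s(x)$. So the limit exists in the $C^1$ topology, uniformly in $x$, and
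\[
DT_x(q)=\eta+O(d(q,x)).
\]
By iteration, the limit exists on all of $W^s(x)$ and is a submersion. This proves (1) and (2). It also shows that $\|Df^n|_{T_qW^s(x)}\|$ is comparable to $\lambda_n(x)$ as $n\to\infty$.

Points on the same leaf satisfy \eqref{e.leaf} by domination, and \eqref{e.leaf} implies $T_x(q)=T_x(q')$ by the definition of $T_x$. Near $x$, at a uniform scale, both the leaves and the level sets of $T_x$ are graphs over $E^{ss}(x)$. Hence they coincide there. By (1), any two points with the same value of $T_x$ have iterates on a common local leaf.
\end{proof}

\subsection{Sparse orbits}
Let $L\ge2$ be a Lipschitz constant for $f$ and $f^{-1}$. Let $Y$ be a heteroclinic point, in either direction, between $\cO(P)$ and a saddle outside $\Lambda$.

\begin{lem}[Sparse orbit]\label{l.sparse}
For every small $\delta$ there are a point $x\in\Lambda$, as close to $P$ as we wish, and constants $j_0,D\ge1$ with the following properties. Put $x_j=f^jx$, and for $j\ge j_0$ let $B_j$ be the open ball with centre $x_j$ and radius
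\[
\rho_j=\delta L^{-D\sqrt j}.
\]
\begin{enumerate}
\item[(SO1)] The balls $B_j$ are pairwise disjoint, and $B_j\cap W^s_\delta(x_i)=\emptyset$ for every $i\in\Z$ with $i\ne j$.
\item[(SO2)] The balls $B_j$ miss the orbits of $P$ and $Y$.
\item[(SO3)] The function $T_x$ is unbounded above and below on $\Lambda\cap W^s(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\varepsilon>0$ smaller than half the expansivity constant of $\Lambda$. We also require $H$ to be at distance more than $10\varepsilon$ from the other points of $\cO(P)\cup\cO(H)$, and from the orbit of the other saddle. Let $V$ be the ball of radius $5\varepsilon$ around $H$, and take $\delta<\varepsilon$.

\smallskip\noindent\emph{The orbit.}
Let $\pi$ be the period of $P$, and consider times $t_1<t_2<\cdots$ with
\[
t_{n+1}-t_n=t_*+n\pi .
\]
Form the pseudo-orbit that equals $f^{i-t_n}(H)$ at the times $i$ closest to $t_n$. If $t_*$ is large and lies in the right residue class modulo $\pi$, its jumps are small. It is then $\varepsilon$-shadowed by the orbit of a point $x\in\Lambda$.

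This orbit is backward asymptotic to $\cO(P)$. Moving the origin of time to the past, we can assume that $x$ is close to $P$ and that $t_1>0$. By expansivity, $x_{t_n}\to H$. A point within distance $\delta$ of $x_i$ lies in $V$ if and only if $i$ is one of the times $t_n$.

\smallskip\noindent\emph{Proof of \emph{(SO1)} and \emph{(SO2)}.}
Define the \emph{signature} of a point as the pair formed by the first two times $i\ge0$ at which its orbit is in $V$, when these exist. If $t_{n-1}<j\le t_n$ (with $t_0=-\infty$), the signature of $x_j$ is $(t_n-j,\ t_{n+1}-j)$. The difference of the two entries determines $n$, and then the first entry determines $j$. So the points $x_j$, $j\in\Z$, have pairwise different signatures.

Every point of $W^s_\delta(x_j)$ has the signature of $x_j$. The times $t_n$ grow quadratically, so there is $D\ge1$ with $t_{n+1}-j\le D\sqrt j$ for all large $j$. A point of $B_j$ follows $x_j$ within distance $\delta$ for $D\sqrt j$ iterates. Hence it also has the signature of $x_j$. This proves (SO1).

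The orbit of $P$ never visits $V$. The orbit of $Y$ visits $V$ finitely many times, so only finitely many differences occur in its signatures, and it meets only finitely many balls. Increasing $j_0$ gives (SO2).

\smallskip\noindent\emph{Proof of \emph{(SO3)}.}
Let $H_0$ be a point of $\cO(H)$ in the local stable manifold of $P$, very close to $P$. Put $H_1=f^{2\pi}H_0$ and $H_2=f^{4\pi}H_0$. By (H2), $T_P(H_0)\neq0$. By Lemma~\ref{l.T}, the value $T_P(H_1)$ lies strictly between $T_P(H_0)$ and $T_P(H_2)$. The submersions $T_{H_1}$ and $T_P$ have the same level sets, so $T_{H_1}$ takes opposite signs at $H_0$ and $H_2$.

The points $x_i$ accumulate on $H_1$ as $i\to+\infty$. When $x_i$ is close to $H_1$, the local product structure gives points $p_0,p_2\in\Lambda\cap W^s_\delta(x_i)$ close to $H_0,H_2$. By continuity, $T_{x_i}$ takes opposite signs at $p_0$ and $p_2$, with moduli at least some constant $\kappa>0$. Then $T_x$ takes opposite signs at $f^{-i}p_0$ and $f^{-i}p_2$, with moduli at least $\kappa/\lambda_i(x)$. This bound tends to infinity with $i$.
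\end{proof}

\section{The connecting lemma}\label{s.count}

We now prove Theorem~\ref{t.connecting}. Section~\ref{ss.dichotomy} reduces it to the case of a non-compact intersection with bounded weak coordinates. In Section~\ref{ss.counting} we find an unvisited ball, and in Section~\ref{ss.moving} we perturb inside it.

\subsection{The dichotomy}\label{ss.dichotomy}
Take $\delta$ so small that the closed $\delta$-neighbourhoods of $\Lambda$ and $\Gamma$ are disjoint and lie in isolating neighbourhoods of these sets. Apply Lemma~\ref{l.sparse} to $(f,\Lambda)$ and to $(f^{-1},\Gamma)$. We obtain points $x^+\in\Lambda$ and $x^-\in\Gamma$, with balls
\[
B_j^+\text{ centred at }f^j(x^+),\qquad B_j^-\text{ centred at }f^{-j}(x^-),\qquad j\ge j_0,
\]
for a common $j_0$. We also obtain functions $T^+$ on $W^s(x^+)$ and $T^-$ on $W^u(x^-)$.

We choose $x^+$ and $x^-$ so close to $P$ and $Q$ that $W^u(x^-)$ and $W^s(x^+)$ have a transverse intersection. Let $Z_0$ be the component of $Z(x^-,x^+)$ containing it. If $Z_0$ is compact, then (CI) holds with $g=f$.

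Suppose that $T^+$ is unbounded on $Z_0$. Since $Z_0$ is connected, $T^+(Z_0)$ contains a half-line. By (SO3), there are $z\in Z_0$ and $p\in\Lambda\cap W^s(x^+)$ with $T^+(z)=T^+(p)$. Then $z\in W^u(x^-)\cap W^{ss}(p)$, and (SC) holds with $g=f$. The same argument applies to $T^-$.

From now on we assume that
\begin{equation}\label{e.case}
Z_0\text{ is not compact, and }T^+\text{ and }T^-\text{ are bounded on }Z_0 .
\end{equation}

\subsection{Counting the visits}\label{ss.counting}
For $z\in Z_0$ write $z_i=f^iz$, and write $x_i^\pm=f^ix^\pm$. Define
\[
b=\min\{n\ge0: z_n\in W^s_\delta(x^+_n)\},\qquad a=\min\{n\ge0: z_{-n}\in W^u_\delta(x^-_{-n})\}.
\]
The points of $Z_0$ with $a+b$ below a given bound form a compact set. By \eqref{e.case}, the function $a+b$ is unbounded on $Z_0$.

\begin{claim}\label{cl.free}
The orbit of $z$ misses at least $\sqrt a+\sqrt b-2j_0-2$ of the balls $B_j^\pm$.
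\end{claim}

\begin{proof}
Consider the balls
\begin{equation}\label{e.balls}
B_j^+\ \text{ with }\ j_0\le j\le b-1+\sqrt b,\qquad B_j^-\ \text{ with }\ j_0\le j\le a-1+\sqrt a .
\end{equation}
They are pairwise disjoint, and there are at least $a+b+\sqrt a+\sqrt b-2j_0-2$ of them.

We check that a point $z_i$ with $i\ge b$ lies in none of these balls. It belongs to $W^s_\delta(x_i^+)$. So it is not in any $B_j^-$, and by (SO1) it is not in $B_j^+$ for $j\neq i$. It remains to consider $i=j$, with $b\le j\le b-1+\sqrt b$. In this case $b\ge1$, and the minimality of $b$ gives $d(z_{b-1},x^+_{b-1})>\delta$. Therefore
\[
d(z_j,x_j^+)>\delta L^{-(j-b+1)}\ge\delta L^{-\sqrt b}\ge\rho_j ,
\]
and $z_j\notin B_j^+$.

Symmetrically, no point $z_i$ with $i\le-a$ lies in the balls \eqref{e.balls}. At most $a+b$ points of the orbit remain, and each of them lies in at most one ball.
\end{proof}

Hence there are points $z\in Z_0$ whose orbits miss a ball $B_j^+$ or $B_j^-$ with $j$ arbitrarily large. Exchanging $f$ and $f^{-1}$ if necessary, we assume that this happens for the balls $B_j^+$.

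\subsection{Moving the horseshoe}\label{ss.moving}
By \eqref{e.case} and (SO3), there is a compact path $K\subset W^s(x^+)$ with $T^+(K)\supset T^+(Z_0)$. There are constants $C>0$ and $\theta\in(0,1)$ such that, for all $q\in K$ and all large $j$,
\begin{equation}\label{e.close}
f^jq\in W^s_\delta(x_j^+),\qquad d(f^jq,x_j^+)\le C\theta^j .
\end{equation}

Take a large $j$ and a point $z\in Z_0$ whose orbit misses $B_j^+$. Choose $q\in K$ with $T^+(q)=T^+(z)$, and put $p=f^jq$. By Lemma~\ref{l.T}, the points $p$ and $z_j$ lie on the same strong stable leaf.

Using a bump function at scale $\rho_j$, we obtain from \eqref{e.close} a diffeomorphism $\varphi$ with compact support in $B_j^+$ such that
\[
\varphi(x_j^+)=p,\qquad d_{C^\nu}(\varphi,\mathrm{id})\le C_\nu\,\theta^j\rho_j^{-\nu}=C_\nu\,\delta^{-\nu}\,\theta^jL^{\nu D\sqrt j}\quad\text{for every }\nu .
\]
For each $\nu$ the bound tends to zero as $j\to\infty$. So $g=f\circ\varphi$ is arbitrarily $C^\infty$ close to $f$. It coincides with $f$ on $\Gamma$, on the orbit of $z$, and, by (SO2), on the orbits of $P$ and $Y$.

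\begin{claim}
The point $f(p)$ belongs to $\Lambda_g$, and $z_{j+1}\in W^{ss}(f(p),g)$.
\end{claim}

\begin{proof}
By (SO1), neither the points $x_i^+$ with $i<j$ nor the points $f^n(p)\in W^s_\delta(x^+_{j+n})$ with $n\ge1$ lie in $B_j^+$. Hence
\[
\dots,\ x^+_{j-1},\ x^+_j,\ f(p),\ f^2(p),\ \dots
\]
is an orbit of $g$. It stays within distance $\delta$ of $\Lambda$, so it is contained in $\Lambda_g$.

The points $f(p)$ and $z_{j+1}$ satisfy \eqref{e.leaf} for $f$. Their forward orbits, and the derivatives along them, are the same for $f$ and $g$. In particular, the stable tangent space at $f(p)$ is unchanged. So they satisfy \eqref{e.leaf} for $g$, and Lemma~\ref{l.T} applied to $\Lambda_g$ gives the claim.
\end{proof}

The backward orbit of $z$ is unchanged, so $z_{j+1}\in W^u(x^-_{j+1},g)$. Thus the pair $(x^-_{j+1},f(p))\in\Gamma_g\times\Lambda_g$ satisfies (SC). This proves Theorem~\ref{t.connecting}.\qed

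\section{Proof of Theorem~\ref{t.main}}\label{s.main}

By Theorem~\ref{t.LT}, it suffices to approximate $f$ by diffeomorphisms with a cycle of co-index one between saddles. Let $\Lambda_0$ and $\Gamma_0$ be the non-trivial basic sets of the cycle, of u-indices $\ell$ and $\ell+k$. If $k=1$, Lemma~\ref{l.restore} and Remark~\ref{r.restore} give the result. Assume that $k\ge2$.

\smallskip\noindent\emph{Step 1: a cycle between simple horseshoes.}
By Lemma~\ref{l.simple}, $f$ is a $C^r$ limit of $C^\infty$ diffeomorphisms for which the continuations of $\Lambda_0$ and $\Gamma_0$ contain simple horseshoes $\Lambda$ and $\Gamma$, with saddles $P$ and $Q$. By Lemma~\ref{l.restore} and Remark~\ref{r.restore}, we can restore both connections of the cycle so that they join $\cO(P)$ and $\cO(Q)$. We take the connection from $Q$ to $P$ transverse. These perturbations are supported away from the horseshoes.

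Replacing the saddles by suitable iterates, we obtain a diffeomorphism, arbitrarily $C^r$ close to $f$, that satisfies the hypotheses of Theorem~\ref{t.connecting}.

\smallskip\noindent\emph{Step 2: the connecting lemma.}
Theorem~\ref{t.connecting} gives a perturbation $g$ and a pair $(x',x)\in\Gamma_g\times\Lambda_g$ satisfying (SC) or (CI). The point $Y$ still belongs to $W^u(\Lambda_g)\cap W^s(\Gamma_g)$.

\smallskip\noindent\emph{Step 3: a split cycle between saddles.}
Choose periodic points $P'\in\Lambda_g$ and $Q'\in\Gamma_g$ very close to $x$ and $x'$. By Lemma~\ref{l.restore} and Remark~\ref{r.restore}, a perturbation near $Y$ connects $W^u(\cO(P'))$ to $W^s(\cO(Q'))$.

In the case (SC), a simultaneous perturbation near the strong connection makes $(Q',P')$ satisfy (SC). In the case (CI), the pair $(Q',P')$ satisfies (CI) by Lemma~\ref{l.open}. In both cases $P'$ and $Q'$ form a cycle, and it is split by (H1).

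Theorem~\ref{t.local} now provides cycles of co-index one arbitrarily $C^r$ close to $f$.\qed

\section{Consequences and examples}\label{s.conseq}

We first deduce Corollary~\ref{c.closure}. Then we return to the cycles studied in \cite{BDKLP}.

\subsection{Proof of Corollary~\ref{c.closure}}
Suppose that the continuations of $\Lambda$ and $\Gamma$ form a cycle for a dense subset of $\mathcal U$. We claim that cycles between non-trivial basic sets are dense in $\mathcal U$.

Fix a non-empty open set $\mathcal V\subset\mathcal U$ and saddles $P\in\Lambda$ and $Q\in\Gamma$. By Remark~\ref{r.restore}, some diffeomorphism in $\mathcal V$ has a cycle between $P$ and $Q$ whose connection from $Q$ to $P$ is transverse. By the inclination lemma, a fragile point $Y$ of this cycle is a limit of points of $W^s(\cO(P))$ whose positive iterates avoid a fixed neighbourhood of $Y$. A perturbation in this neighbourhood creates a transverse homoclinic orbit of $P$. This orbit persists on a non-empty open set $\mathcal V_1\subset\mathcal V$.

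The same argument inside $\mathcal V_1$ gives a non-empty open set $\mathcal V_2\subset\mathcal V_1$ on which $Q$ also has a transverse homoclinic orbit. Some diffeomorphism in $\mathcal V_2$ has a cycle between $P$ and $Q$, and both saddles now lie in non-trivial basic sets. This proves the claim. With Theorem~\ref{t.main}, it gives the last statement of the corollary.

Finally, set (4) is contained in set (3). By the claim, (3) lies in the closure of (1). By Theorem~\ref{t.main}, (1) lies in the closure of (2). By Remark~\ref{r.restore} and Theorem~\ref{t.LT}, (2) lies in the closure of (4).\qed

\subsection{Non-escaping cycles in higher regularity}
A non-escaping cycle in the sense of \cite{BDKLP} has two one-dimensional central bundles in a dominated splitting, so it is split. By definition it satisfies both cases of (SC). Hence Theorems~\ref{t.local} and~\ref{t.LT} show that a $C^r$ diffeomorphism with a non-escaping cycle is a $C^r$ limit of diffeomorphisms with $C^1$ robust cycles, for every $1\le r\le\infty$. For this conclusion one strong connection is enough, and the co-index may be arbitrary.

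\end{document}
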